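\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\widehat{h}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\oa}{\mathrm{oa}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
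\newcounter{nrem}[section]
\newcommand{\rem}{\medskip\stepcounter{nrem}\noindent\textbf{Remark \thesection.\thenrem.\ }}
\newcounter{ndef}[section]
\newcommand{\defi}{\medskip\stepcounter{ndef}\noindent\textbf{Definition \thesection.\thendef.\ }}
\newcommand{\demo}{\noindent\textit{Proof}: }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{Intersections with subgroups of complementary dimension, alternating Galois groups, and small points on C.M.\ abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} Let $X$ be a subvariety of dimension $d$ of a C.M.\ abelian variety over a number field. The Zilber--Pink conjecture concerns the intersection of $X$ with subgroups of codimension $d+1$. We study codimension $d$, where the intersection is in general infinite. We prove that the Galois group of a non-anomalous point of this intersection has an alternating composition factor whose degree is at least a fixed power of the degree of the abelian subvariety attached to the point, as soon as the latter is large. Hence the points that are solvable by radicals lie on the torsion translates of finitely many abelian subvarieties. The proof rests on a height lower bound: a point can be small only because it is obtained by division, or because its Galois group involves a large alternating group. The same method gives the conjecture of David and Hindry in terms of the degree, with no logarithmic loss, for all solvable points of a simple C.M.\ abelian variety.

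\tableofcontents

\bigskip
\noindent\textit{classification:} 11G50, 11G10, 14K22, 11R32, 20B15

\medskip
\noindent\textit{keywords:} abelian varieties, Lehmer's problem, Zilber--Pink conjecture, Galois groups

\section{Introduction}

\subsection{Introduction}

\noindent Let $A$ be an abelian variety over a number field $K$ and $X$ a subvariety of dimension $d$. Write $A^{[r]}$ for the union of the algebraic subgroups of $A$ of codimension at least $r$. If $X$ lies in no proper algebraic subgroup, the Zilber--Pink conjecture predicts that $X\cap A^{[d+1]}$ is not Zariski dense in $X$. Ratazzi \cite{ratazzi}, building on Bombieri--Masser--Zannier \cite{BMZ} and R\'emond \cite{remond}, proved this for curves in a power of a simple C.M.\ abelian variety, by means of a height lower bound of Lehmer type. Carrizosa \cite{carrizosa} then sharpened that bound. Habegger and Pila \cite{HP} treated curves in all abelian varieties, and a proof in all dimensions appears in the recent preprint \cite{openai}.

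\medskip
\noindent Here we go one step further and consider $X\cap A^{[d]}$. This set is in general infinite, and Habegger \cite{habegger} showed that it has bounded height outside the anomalous locus. We prove, for $A$ of C.M.\ type, that its points have very large Galois groups (Theorem \ref{main}). In particular a finiteness statement still holds in this critical codimension for the points defined over the maximal solvable extension of $K$ (Corollary \ref{solv}). The closest earlier result known to us is due to Ostafe, Sha, Shparlinski and Zannier \cite{OSSZ}. It concerns curves in tori and points over the maximal \emph{abelian} extension.

\medskip
\noindent As in \cite{ratazzi}, the geometric statement is deduced from a height lower bound (Theorem \ref{height}). We obtain this bound by applying Carrizosa's theorem to several conjugates of one point. This device is due to Amoroso and David \cite{AD}. It was developed by Amoroso and Masser \cite{AM} and, on elliptic curves, by Galateau and Mah\'e \cite{GM}. These authors work in a Galois extension, where the conjugates cost nothing in degree. We show that, for an arbitrary point, one can \emph{choose} many independent conjugates generating a field of small degree, unless a large alternating group prevents it (Proposition \ref{orbit}).

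\subsection{Statements}

\subsubsection{Height lower bounds}

\noindent Throughout, $A/K$ has dimension $g$, $\LL$ is a symmetric ample line bundle on $A$, and $\h$ is the associated N\'eron--Tate height. ``Simple'' means geometrically simple. We put $F=K(A_{\tors})$. In terms of degrees, the two problems considered in \cite{DH} and \cite{ratazzi} read as follows.

\begin{conj}\label{lehmer}\textnormal{\textbf{(Abelian Lehmer problem)}} There is $c>0$ such that every $P\in A(\Kb)$ lying in no proper algebraic subgroup satisfies $\h(P)\ge c\,[K(P):K]^{-1/g}$.
\end{conj}

\begin{conj}\label{relative}\textnormal{\textbf{(Relative version)}} The same holds with $[F(P):F]$ in place of $[K(P):K]$.
\end{conj}

\noindent In the C.M.\ case both are known up to logarithms, after the successive results of \cite{DH}, \cite{ratazzi} and \cite{carrizosa}.

\begin{quoted}\label{carr}\textnormal{\textbf{(Carrizosa \cite{carrizosa})}} Let $A/K$ be of C.M.\ type. There are $c(A/K,\LL)>0$ and $\kappa(g)>0$ such that every $P\in A(\Kb)$ lying in no proper algebraic subgroup satisfies
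\[\h(P)\ge c(A/K,\LL)\,D^{-1/g}(\log 2D)^{-\kappa(g)},\qquad D=[F(P):F].\]
\end{quoted}

\defi For a finite group $G$, let $m(G)\ge2$ be the largest $m$ such that the alternating group $\Alt_m$ is a subquotient of $G$. For $P\in A(\Kb)$ we put $D(P)=[F(P):F]$. We let $G(P)$ be the Galois group of the normal closure of $F(P)/F$, and we put $m(P)=m(G(P))$. Finally $t(P)$ is the number of conjugates of $P$ over $F$ that differ from $P$ by a torsion point.

\medskip
\noindent We call $P$ \emph{solvable} if it is defined over a solvable Galois extension of $K$. Then $m(P)\le4$.

\begin{theo}\label{height} Let $A/K$ be of C.M.\ type and $\e>0$. There are $c,b>0$, depending only on $A/K$, $\LL$ and $\e$, such that every $P\in A(\Kb)$ of infinite order satisfies
\[\h(P)\ge \frac{c}{t(P)^{2}\,m(P)^{b}\,D(P)^{\e}}.\]
\end{theo}

\noindent When $A$ is simple, the method allows us to replace the logarithm of the degree, in the theorem of David and Hindry \cite{DH}, by the logarithm of $m(P)$.

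\begin{theo}\label{simple} Let $A/K$ be simple and of C.M.\ type. There is $c(A/K,\LL)>0$ such that every $P\in A(\Kb)$ of infinite order satisfies
\[\h(P)\ge c(A/K,\LL)\,[K(P):K]^{-1/g}\,\bigl(\log 2m(P)\bigr)^{-\kappa(g)}.\]
In particular the inequality of Conjecture \ref{lehmer} holds for all solvable points of $A$ of infinite order.
\end{theo}

\rem We do not prove Conjectures \ref{lehmer} and \ref{relative} in general. For a point whose Galois group is the full symmetric group, our bounds add nothing to Theorem \ref{carr}.

\subsubsection{Intersections with subgroups of complementary dimension}

\noindent Let $X\subset A$ be a geometrically irreducible closed subvariety of dimension $d\ge1$. An irreducible closed subvariety $Y\subset X_{\Kb}$ is \emph{anomalous} if it lies in a translate of an abelian subvariety $B$ with
\[\dim Y>\max\{0,\ d-\codim B\}.\]
We write $X^{\oa}$ for the complement in $X$ of the union of the anomalous subvarieties. If $X$ is a transverse curve, that is, a curve lying in no translate of a proper abelian subvariety, then $X^{\oa}=X$.

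\begin{quoted}\label{bht}\textnormal{\textbf{(Habegger \cite{habegger})}} The height $\h$ is bounded on $X^{\oa}(\Kb)\cap A^{[d]}$.
\end{quoted}

\noindent For $x\in A(\Kb)$, let $H_x$ be the identity component of the smallest algebraic subgroup containing $x$. Then $x\in H_x+A_{\tors}$, and $x\in A^{[d]}$ if and only if $\codim H_x\ge d$. Our main result is the following.

\begin{theo}\label{main} Let $A/K$ be of C.M.\ type. There is $c=c(A/K,\LL,X)>0$ with the following property. For every $x\in X^{\oa}(\Kb)\cap A^{[d]}$ with $\deg_{\LL}H_x\ge1/c$, the group $G(x)$ has a composition factor $\Alt_m$ with
\[m\ge\max\{5,\ (\deg_{\LL}H_x)^{c}\}.\]
\end{theo}

\noindent We shall see that $D(x)\ll\deg_{\LL}H_x$. So the theorem is best possible up to the value of $c$.

\begin{cor}\label{solv} Let $A/K$ be of C.M.\ type.
\begin{enumerate}
\item There are finitely many abelian subvarieties $B_1,\dots,B_k$ of codimension at least $d$ such that every solvable point of $X^{\oa}\cap A^{[d]}$ lies in $\bigcup_i(B_i+A_{\tors})$.
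\item Only finitely many solvable points of $X^{\oa}$ lie on an abelian subvariety of codimension at least $d$.
\end{enumerate}
Both statements hold more generally for the points $x$ with $m(x)$ below any given bound.
\end{cor}

\noindent For example, let $E$ be the curve $y^2=z^3+z$, and let $X\subset E^2$ consist of the pairs $(P_1,P_2)$ with $z(P_2)=z(P_1)+1$. This curve is transverse, so it contains only finitely many torsion points. For all but finitely many $(a:b)\in\mathbb{P}^1(\Q(i))$, with $a,b\in\Z[i]$, these are the only points of $X$ with $aP_1+bP_2\in E_{\tors}$ that can be expressed by radicals.

\rem The subvarieties $B_i$ cannot be avoided. If a curve $C\subset E^2$ has degree at most $4$ over the first factor, as in the example, then its points above $E_{\tors}$ are all solvable. The restriction to $X^{\oa}$ cannot be avoided either. Indeed, let $\gamma\in E(K)$ have infinite order. For each $n$, the curve $C\times\{\gamma\}$ has solvable points on the subgroup $x_1=nx_3$ of $E^3$.

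\rem In Theorems \ref{height} and \ref{main}, complex multiplication is used only through Theorem \ref{carr}. These theorems and Corollary \ref{solv} therefore hold for all abelian varieties if Conjecture \ref{relative} does. The proofs use the classification of the finite simple groups, which is not needed for the statements on solvable points.

\medskip
\noindent\textbf{Plan of the article.} Section 2 contains the preliminaries. In Section 3 we prove a result on the orbits of finite linear groups and deduce Theorem \ref{height}. Section 4 proves Theorem \ref{main}. There we construct from $x$ a point $P$ of small height, and use the geometry of $X$ to bound $t(P)$. Section 5 proves Theorem \ref{simple}. The appendix gives, for the solvable points of an arbitrary abelian variety, a lower bound whose exponent does not depend on $g$.

\section{Arithmetic and geometric preliminaries}

\noindent The constants implied by $\ll$ and $\gg$ depend only on $A/K$, $\LL$, $X$ and on the parameters $\e$, $r$ when these occur. Replacing $K$ by a finite extension increases none of $[K(P):K]$, $D(P)$, $t(P)$, $m(P)$, and it changes $D(P)$ by a bounded factor. We may thus assume that $X$, the simple factors of $A$ and all homomorphisms involved are defined over $K$. We may also assume that $\LL$ is very ample. Products carry the product line bundles.

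\subsection{Conjugates modulo torsion}\label{conjugates}

\noindent Put $\Gamma=\Gal(\Kb/F)$. Let $P\in A(\Kb)$, let $v$ be its class in the $\Q$-vector space $A(\Kb)\otimes\Q$, and let $\Gamma_v$ be the stabiliser of $v$ in $\Gamma$. Since $\Gamma$ fixes $A_{\tors}$, the map $\sigma\mapsto\sigma P-P$ is a homomorphism $\Gamma_v\to A_{\tors}$. Its image $T(P)$ is a finite group, and
\begin{equation}\label{DT}
\Gamma_vP=P+T(P),\qquad t(P)=|T(P)|,\qquad D(P)=t(P)\,|\Gamma v|.
\end{equation}
The point $t(P)P$ is fixed by $\Gamma_v$. The group $\Gamma$ acts on the span of $\Gamma v$ through $G(P)$.

\subsection{Independent points}

\begin{lemma}\label{indep} Let $A$ be of C.M.\ type and $r\ge1$. Let $P_1,\dots,P_r\in A(\Kb)$ be linearly independent over $\Z$, and put $\Delta=[F(P_1,\dots,P_r):F]$. Then
\[\max_j\h(P_j)\gg\Delta^{-4g/r}.\]
\end{lemma}
\demo Put $\eta=\max_j\h(P_j)$. We may suppose $\eta\le1$. Fix an isogeny from $A$ to $\prod_lA_l^{n_l}$, where the $A_l$ are simple, pairwise non-isogenous, of dimension $g_l$. There are at most $g$ coordinate projections. For one of them, say $\pi:A\to A_i$, the points $\pi(P_j)$ generate a group of rank at least $r/g$. The division algebra $\End(A_i)\otimes\Q$ has dimension at most $2g_i$. After renumbering, $\pi(P_1),\dots,\pi(P_s)$ are therefore independent over $\End(A_i)$, for some $s\le r$ with $sg_i\ge r/(2g)$.

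We now add the other simple factors, so that the torsion field is $F$. For $l\ne i$, fix a point $\gamma_l\in A_l(\Kb)$ of infinite order. Put $N=\lceil\eta^{-1/2}\rceil$ and choose $R_l$ with $NR_l=\gamma_l$. Consider
\[R=\bigl(\pi(P_1),\dots,\pi(P_s),(R_l)_{l\ne i}\bigr)\in B:=A_i^s\times\prod_{l\ne i}A_l .\]
We have $K(B_{\tors})=F$, and $R$ lies in no proper algebraic subgroup of $B$. With $g'=\sum_{l\ne i}g_l$ we have
\[\dim B=sg_i+g',\qquad \h(R)\ll\eta,\qquad [F(R):F]\ll\Delta N^{2g'}\ll\Delta\eta^{-g'}.\]
For a given $r$ there are finitely many possible $B$. Theorem \ref{carr} gives $\h(R)^{\dim B-1/2}\gg[F(R):F]^{-1}$, hence $\eta^{sg_i-1/2}\gg\Delta^{-1}$. It remains to note that $sg_i-1/2\ge sg_i/2\ge r/(4g)$.\fin

\subsection{Degrees}\label{degrees}

\noindent The degree of a closed subset of a projective space is the sum of the degrees of its irreducible components. On an abelian variety it is invariant under translation. Let $\rho$ be the rank of $\End(A)$. We fix a $\Z$-basis of $\End(A)$, and we let $\|\cdot\|$ be the Euclidean norm on $\End(A)\otimes\R$ for which it is orthonormal. We use three standard facts.

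\begin{enumerate}
\item[(D1)] We have $\deg(Z\cap Z')\le\deg Z\cdot\deg Z'$ (B\'ezout's inequality).
\item[(D2)] Any intersection of closed subsets of $\mathbb{P}^n$ of degree at most $\Delta$ has degree at most $\Delta^n$. Indeed, each of them is the zero set of forms of degree at most $\Delta$ (see \cite{heintz}).
\item[(D3)] Let $\varphi=(f_1,\dots,f_\rho):A\to A^\rho$ with $f_j\in\End(A)$, $\|f_j\|\le N$ and $N\ge1$. For closed $Z\subset A$ and $Y\subset A^\rho$ we have $\deg\varphi(Z)\ll N^{2g}\deg Z$ and $\deg\varphi^{-1}(Y)\ll N^{2g}\deg Y$. This follows from (D1), since the graph of $\varphi$ has degree $\ll N^{2g}$.
\end{enumerate}

\section{Proof of Theorem \ref{height}}

\noindent The \emph{rank} of a set of vectors is the dimension of its span. If $G$ acts on a set containing $Y$, then $G_{(Y)}$ is the pointwise stabiliser of $Y$. By Minkowski's theorem there is an integer $J(r)$ that bounds the order of every finite subgroup of $\GL_k(\Q)$ with $k<r$. We take it larger than the order of every sporadic simple group and of the Tits group. Thus:
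\begin{equation}\label{mink}
\text{an orbit on which a finite $\Q$-linear group induces a group of order $>J(r)$ has rank $\ge r$.}
\end{equation}

\subsection{Primitive orbits}

\noindent We need the following known facts on finite groups.

\begin{quoted}\label{groups}
\begin{enumerate}
\item \textnormal{(O'Nan--Scott, see \cite[Ch.~4]{DM})} The socle of a primitive permutation group of degree $n$ is transitive. Either it is abelian and regular, or it is a product of $k\le\log_2n$ isomorphic non-abelian simple groups.
\item \textnormal{(\cite{LS}, \cite[Ch.~5]{KL})} There is an absolute constant $C$ with the following property. If $T$ is a simple group of Lie type, of untwisted rank $\ell$ over $\F_q$, then $|T|\le q^{C\ell^2}$ and $|\Out T|\le q^{C\ell}$, and every proper subgroup of $T$ has index at least $q^{\ell/C}$.
\end{enumerate}
\end{quoted}

\noindent Any $r$ elements of an orbit of size $n$ have a stabiliser of index at most $n^r$. The point of the next lemma is to replace the exponent $r$ by $O(\log r)$.

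\begin{lemma}\label{primitive} There are an absolute constant $C_0$ and, for each $r\ge2$, a constant $b_0=b_0(r)$ with the following property. Let $W$ be a $\Q$-vector space of dimension at least $r$ and $G$ a finite subgroup of $\GL(W)$. Let $\Omega$ be an orbit of size $n$ that spans $W$ and on which $G$ acts primitively. Then there is $Y\subset\Omega$ of rank at least $r$ with
\[[G:G_{(Y)}]\le b_0\,m(G)^{b_0}\,n^{C_0\log r}.\]
\end{lemma}
\demo The action on $\Omega$ is faithful. Put $J=J(r)$ and $s=\lceil2\log_2r\rceil+2$. If $n\le J$, take $Y=\Omega$. Suppose from now on that $n>J$.

We shall take $Y=Se$ for a subgroup $S$ of $G$ and some $e\in\Omega$. An element that fixes $e$ and centralises $S$ fixes $Se$ pointwise, so
\[[G:G_{(Se)}]\le n\,[G:C_G(S)].\]
It is therefore enough to find $S$ and $e$ such that $Se$ has rank at least $r$ and $S$ has a large centraliser. Below, the constants in $O(\cdot)$ are absolute.

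\medskip
\noindent\textit{Case 1: the socle $U$ is abelian.} Take any $e\in\Omega$. The representation $W\otimes\C$ of $U$ is generated by $e$. So it is a sum of $\dim W$ distinct characters, and $e$ has a non-zero component along each of them. Choose $r$ of these characters. Two distinct characters agree on at most half of $U$, and $\binom r2 2^{-s}<1$. Hence there are $u_1,\dots,u_s\in U$ such that our $r$ characters remain distinct on $S=\langle u_1,\dots,u_s\rangle$. Then $Se$ has rank at least $r$. Each $u_j$ has at most $|U|=n$ conjugates in $G$, so $[G:C_G(S)]\le n^s$.

\medskip
\noindent In the other cases the socle is $T_1\times\dots\times T_k$, with $T_j\simeq T$ simple non-abelian and $k\le\log_2n$. The group $G$ permutes the $T_j$. For a subgroup $S$ of $T_j$ we thus have
\begin{equation}\label{centr}
[G:C_G(S)]\le k\,|\Out T|\,[T_j:C_{T_j}(S)].
\end{equation}

\noindent\textit{Case 2: $|T|\le J$.} Take any $e\in\Omega$. Let $S$ be a product of some of the $T_j$, with $Se\ne\Omega$. Since the socle is transitive, some further factor $T_j$ does not stabilise $Se$, and the orbit of $e$ under $S\times T_j$ is at least twice as large. As $n>J$, we obtain a product $S$ of $u\le1+\log_2J$ factors with $|Se|>J$. By (\ref{mink}) the rank of $Se$ is at least $r$. By (\ref{centr}) we have $[G:C_G(S)]\le(J!\,\log_2n)^u\le b_0n$.

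\medskip
\noindent\textit{Case 3: $T=\Alt_\mu$ and $|T|>J$.} Let $u$ be the least integer with $u!/2>J$. Let $S\subset T_1$ be the alternating group on $u$ of the $\mu$ letters, and let $e$ be a point moved by $S$. As $S$ is simple, it acts faithfully on $Se$, and (\ref{mink}) applies. By (\ref{centr}) we have $[G:C_G(S)]\le2k\mu^u\le2n\,m(G)^u$.

\medskip
\noindent By the classification, in the remaining cases $T$ is of Lie type, of rank $\ell$ over a field $\F_q$ of characteristic $p$, and $|T|>J$. Since $T_1$ acts non-trivially on $\Omega$, Theorem \ref{groups} gives $q^\ell\le n^{C}$.

\medskip
\noindent\textit{Case 4: $\ell\le2s+8$.} Take $S=T_1$ and a point $e$ moved by $S$. Again (\ref{mink}) applies, and (\ref{centr}) gives $[G:C_G(S)]\le k\,q^{O(\ell^2)}\le n^{O(s)}$.

\medskip
\noindent\textit{Case 5: $\ell>2s+8$.} Then $T$ is classical. Its natural module has dimension $\delta\le2\ell+1$ over $\F_q$ or $\F_{q^2}$. In the linear case, let $\SL_s(\F_p)$ act on the first $s$ coordinates. In the other cases the Witt index is at least $s$. We then let $\SL_s(\F_p)$ act on a totally singular subspace of dimension $s$, contragrediently on a dual totally singular subspace, and trivially on the orthogonal complement of their sum. As $\SL_s(\F_p)$ is perfect, we get a non-trivial homomorphism $\SL_s(\F_p)\to T_1$. Let $S$ be its image and $e$ a point moved by $S$.

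The group $\SL_s(\F_p)$ is generated by the $s$ elementary matrices $I+E_{j,j+1}$, $j\in\Z/s\Z$. Each acts on the natural module by a matrix $\gamma$ such that $\gamma-1$ has rank at most $2$. This condition is invariant under conjugation, and at most $q^{8\delta}$ matrices satisfy it. Hence $[T_1:C_{T_1}(S)]\le q^{8\delta s}$, and $[G:C_G(S)]\le n^{O(s)}$ by (\ref{centr}).

Finally, the span of $Se$ is a non-trivial representation of $\SL_s(\F_p)$. The subgroup of matrices $I+\sum_{j>1}a_jE_{1j}$ acts non-trivially on it, because its conjugates generate $\SL_s(\F_p)$. This subgroup is isomorphic to $\F_p^{s-1}$, and its non-trivial characters are permuted transitively by $\SL_{s-1}(\F_p)$. So all of them occur, and $Se$ has rank at least $p^{s-1}-1\ge r$.\fin

\subsection{Arbitrary orbits}

\begin{prop}\label{orbit} There are an absolute constant $C_1$ and, for each $r\ge2$, an integer $b=b(r)\ge1$ with the following property. Let $\Omega$ be an orbit of a finite group $G$ acting linearly on a $\Q$-vector space. Either $|\Omega|\le b$, or $\Omega$ contains a set $Y$ of $r$ linearly independent vectors with
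\[[G:G_{(Y)}]\le b\,m(G)^{b}\,|\Omega|^{C_1\log r}.\]
\end{prop}
\demo If $\Omega$ has rank less than $r$, then $|\Omega|\le J(r)$. Suppose that it has rank at least $r$. Fix $v\in\Omega$ and a chain $G=G_0\supset G_1\supset\dots\supset G_l$ ending with the stabiliser of $v$, each term being a maximal subgroup of the preceding one. Put $\Omega_i=G_iv$, and let $i<l$ be the largest index such that $\Omega_i$ has rank at least $r$. Then $|\Omega_{i+1}|\le J(r)$. The $n=[G_i:G_{i+1}]$ translates of $\Omega_{i+1}$ under $G_i$ form a partition of $\Omega_i$. We call them \emph{blocks}. Let $\overline{G}$ be the primitive group induced by $G_i$ on the set of blocks.

Suppose that $\mathcal{Y}$ is a set of blocks whose union has rank at least $r$. Let $Y$ consist of $r$ independent vectors of this union. Then
\begin{equation}\label{blocks}
[G:G_{(Y)}]\le[G:G_i]\ [\overline{G}:\overline{G}_{(\mathcal{Y})}]\ J(r)^r,\qquad\text{and}\qquad n\,[G:G_i]\le|\Omega|.
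\end{equation}

To choose $\mathcal{Y}$ we make the action on the blocks linear. Fix a rational, positive definite, $G$-invariant quadratic form on the span of $\Omega$. To each block attach the orthogonal projector onto its span. The group $G_i$ acts on these projectors by conjugation. The stabiliser of the projector attached to $\Omega_{i+1}$ contains $G_{i+1}$. It is not $G_i$, because $\Omega_i$ and $\Omega_{i+1}$ have different ranks. So it equals $G_{i+1}$. The blocks are thereby identified with an orbit of $\overline{G}$ in a faithful rational representation.

If this orbit has rank less than $r^2$, then $|\overline{G}|\le J(r^2)$, and we take all the blocks for $\mathcal{Y}$. Otherwise we apply Lemma \ref{primitive} with $r^2$ in place of $r$. It gives a set $\mathcal{Y}$ of blocks whose projectors span a space of dimension at least $r^2$, with
\[[\overline{G}:\overline{G}_{(\mathcal{Y})}]\le b_0\,m(G)^{b_0}\,n^{2C_0\log r}.\]
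Let $W'$ be the span of the union of these blocks. Our projectors map into $W'$ and vanish on its orthogonal complement. Hence $(\dim W')^2\ge r^2$. In both cases (\ref{blocks}) gives the result.\fin

\subsection{Conclusion}

\noindent Fix $r\ge2$ with $4gC_1(\log r)/r\le\e$, and let $b=b(r)$. Let $v$ be the class of $P$, and put $\Omega=\Gamma v$ and $Q=t(P)P$. For $\sigma\in\Gamma$, the point $\sigma Q$ is fixed by the stabiliser of $\sigma v$.

If $|\Omega|\le b$, then $D(Q)\le b$, and Lemma \ref{indep} applied to the single point $Q$ gives $\h(Q)\gg1$. Otherwise Proposition \ref{orbit}, applied to $G(P)$, provides $r$ independent conjugates of $Q$ that generate an extension of $F$ of degree at most $b\,m(P)^bD(P)^{C_1\log r}$. They all have the same height, so Lemma \ref{indep} gives
\[\h(Q)\gg m(P)^{-4gb/r}D(P)^{-\e}.\]
Since $\h(Q)=t(P)^2\,\h(P)$, this proves Theorem \ref{height}.\fin

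\section{Proof of Theorem \ref{main}}

\noindent The proof has three steps.
\begin{enumerate}
\item We consider the span of the endomorphisms $f$ for which $\h(f(x))$ is small. At a well-chosen scale, it has a basis of moderate norm.
\item We bound $t(\varphi(x))$, where $\varphi$ is the homomorphism formed by this basis. This is where we use that $x$ is not anomalous.
\item We thus obtain a small point whose smallness is not due to division. By Theorem \ref{height} it must be due to an alternating group.
\end{enumerate}

\subsection{Preliminaries}

\noindent Fix $x\in X^{\oa}(\Kb)\cap A^{[d]}$. Put $H=H_x$ and $M=\deg_{\LL}H$, and let $\xi$ be a torsion point with $x\in H+\xi$. The set $X\cap(H+\xi)$ is stable under $\Gamma$. Its components of positive dimension are anomalous, since $\codim H\ge d$. So $x$ and its conjugates are isolated points of this set, and (D1) gives
\begin{equation}\label{degx}
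D(x)\ll M.
\end{equation}
The function $|f|_x=\h(f(x))^{1/2}$ on $\End(A)$ extends to a seminorm on $\End(A)\otimes\R$. By Theorem \ref{bht} there is $c_1\ge1$, independent of $x$, such that
\begin{equation}\label{seminorm}
|f|_x\le c_1\|f\|.
\end{equation}
Let $I$ be the set of $f\in\End(A)$ with $|f|_x=0$. These are the $f$ for which $f(x)$ is torsion, that is, those with $f(H)=0$. By Poincar\'e's reducibility theorem, $H$ is the identity component of $\bigcap_{f\in I}\ker f$.

\subsection{Endomorphisms that are small at $x$}

\noindent For $\tau>0$, let $V(\tau)\subset\End(A)\otimes\R$ be the real span of the $f\in\End(A)$ with $|f|_x\le\tau$. It contains $I$ and increases with $\tau$. The next lemma is an application of Dirichlet's theorem, of the kind used in this subject since \cite{BMZ}.

\begin{lemma}\label{basis} Suppose that $2\rho\tau\le\tau'\le1$ and $V(\tau)=V(\tau')=V$. Then $V\cap\End(A)$ has a $\Z$-basis whose elements have norm $\ll\tau'^{-\rho}$.
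\end{lemma}
\demo Write an element of $V$ in a basis made of endomorphisms $f$ with $|f|_x\le\tau$, and round the coefficients. We see that it lies within $\rho\tau\le\tau'/2$ of $V\cap\End(A)$ for the seminorm $|\cdot|_x$.

Let $(u_j)$ be an orthonormal basis of $V$ and put $Q=\lceil2\rho c_1/\tau'\rceil$. By Dirichlet's theorem there are integers $1\le k_j\le Q^\rho$ and $f_j\in\End(A)$ with
\[\|k_ju_j-f_j\|\le\frac{\sqrt\rho}{Q}\le\frac{\tau'}{2c_1\sqrt\rho}.\]
By (\ref{seminorm}) and the first remark, there is $f'_j\in V\cap\End(A)$ with $|f_j-f'_j|_x\le\tau'$. Thus $f_j-f'_j\in V(\tau')=V$, and so $f_j\in V$. Each $f_j/k_j$ is within $1/(2\sqrt\rho)$ of $u_j$, so the $f_j$ are linearly independent. They have norm at most $Q^\rho+1$. A lattice containing a maximal independent family of such vectors has a basis of norm at most $\rho(Q^\rho+1)$.\fin

\subsection{Bounding the torsion translates}

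\noindent The proof of the next lemma is a descent on stabilisers, as in Philippon's zero estimate \cite{philippon}.

\begin{lemma}\label{translates} There is $C_2\ge1$, depending only on $(A,\LL)$, with the following property. Let $\varphi:A\to A^\rho$ and $N$ be as in \textnormal{(D3)}. Suppose that the identity component $B$ of $\ker\varphi$ has codimension greater than $d$. Then $t(\varphi(x))\ll N^{C_2}$.
\end{lemma}
\demo We begin with a geometric observation. Let $Z_0\subset X$ be an irreducible closed subvariety meeting $X^{\oa}$. We claim that
\begin{equation}\label{claim}
\dim\varphi(Z_0)=\dim Z_0,\quad\text{and the stabiliser of $\varphi(Z_0)$ is finite.}
\end{equation}
Let $B'$ be an abelian subvariety of $A$, and let $u$ be the dimension of the generic fibre of the map from $Z_0$ to its image in $A/B'$. The fibre through a point of $X^{\oa}$ has dimension at least $u$ at that point. Hence
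\begin{equation}\label{fibre}
u\le\max\{0,\ d-\codim B'\}.
\end{equation}
Taking $B'=B$ gives $u=0$, which is the first half of (\ref{claim}). The stabiliser of $\varphi(Z_0)$ lies in $\varphi(A)$. So its identity component is $\varphi(B')$ for an abelian subvariety $B'\supset B$. As $\varphi(Z_0)$ is a union of cosets of $\varphi(B')$, for this $B'$ we have
\[u=\dim B'-\dim B=\codim B-\codim B'>d-\codim B'.\]
By (\ref{fibre}) we get $u=0$, so $B'=B$. This proves (\ref{claim}).

\medskip
Put $y=\varphi(x)$ and $T=T(y)$. Let $v$ be the class of $y$, and put $\Sigma=\Gamma_vx$. Then $\Sigma\subset X^{\oa}$, and $\varphi(\Sigma)=y+T$ by (\ref{DT}). Call a closed set $Z\subset X$ \emph{admissible} if it contains $\Sigma$ and each of its components meets $\Sigma$. The set $X$ is admissible.

Let $Z$ be admissible, of dimension $e$, and put $\Delta=N\deg Z$. We show that either $|T|\ll\Delta^{O(1)}$, or there is an admissible set of dimension less than $e$ and of degree $\ll\Delta^{O(1)}$. Here the exponents depend only on $(A,\LL)$. The lemma follows by at most $d+1$ applications of this alternative.

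If $e=0$, then $|T|\le|\Sigma|\le\deg Z$. Suppose $e\ge1$, and put
\[Y=\varphi(Z),\qquad Y'=\bigcap_{\theta\in T}(Y-\theta).\]
Since $T$ is a group and $Y\supset y+T$, we have $Y'\supset y+T$. Let $Z'$ be the union of the components of $Z\cap\varphi^{-1}(Y')$ that meet $\Sigma$. It is admissible, and $\deg Z'\ll\Delta^{O(1)}$ by (D1), (D2) and (D3). If $\dim Z'<e$ we are done.

Otherwise $Z$ has a component $Z_0$ of dimension $e$ such that $Y_0=\varphi(Z_0)$ satisfies $Y_0+T\subset Y$. By (\ref{claim}) we have $\dim Y_0=e\ge\dim Y$. So the translates $Y_0+\theta$, $\theta\in T$, are components of $Y$, and at most $\deg Y$ of them are distinct. The stabiliser of $Y_0$ is $\bigcap_{z\in Y_0}(Y_0-z)$. It is finite by (\ref{claim}), so its order is $\ll\Delta^{O(1)}$ by (D2). Hence $|T|\ll\Delta^{O(1)}$.\fin

\subsection{Choice of the parameters}

\noindent Put
\[a=4C_2\rho,\qquad \eta_i=\frac{1}{4g\rho\,a^{i}},\qquad \tau_i=M^{-\eta_i}\qquad(0\le i\le\rho+1),\qquad \e=\frac{\eta_\rho}{2}.\]
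The numbers $\eta_i$ and $\e$ do not depend on $x$. We may assume that $M$ is large, so that $2\rho\tau_i\le\tau_{i+1}$ for $i\le\rho$.

The $\rho+2$ spaces $V(\tau_i)$ form an increasing chain in a space of dimension $\rho$. So there is $i\le\rho$ with $V(\tau_i)=V(\tau_{i+1})=:V$. We define two homomorphisms $A\to A^\rho$, using zero components where necessary.
\begin{itemize}
\item The components of $\varphi$ are the basis of $V\cap\End(A)$ given by Lemma \ref{basis}. Their norms are at most some $N\ge1$ with $N\ll M^{\rho\eta_{i+1}}$.
\item The components of $\psi$ are endomorphisms $f$ that span $V$ and satisfy $|f|_x\le\tau_i$.
\end{itemize}
Then $\psi=U\varphi$ for an integer matrix $U$, and $\varphi=U'\psi$ for a rational matrix $U'$.

Let $B$ be the identity component of $\ker\varphi$. Since $I\subset V$, we have $B\subset H$. If $B=H$, then (D3) gives $M\le\deg\ker\varphi\ll N^{2g}\ll M^{1/2}$, which is false for large $M$. Hence $B\subsetneq H$. It follows that $\codim B>d$ and that $y=\varphi(x)$ has infinite order. Lemma \ref{translates} now gives
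\[t(y)\ll M^{C_2\rho\eta_{i+1}}=M^{\eta_i/4}.\]

\subsection{Conclusion}

\noindent Put $P=\psi(x)=Uy\in A^\rho(\Kb)$. Because of the matrix $U'$, the point $P$ has infinite order, and the classes of $P$ and $y$ modulo torsion have the same stabiliser in $\Gamma$. Thus $T(P)=U\,T(y)$. Moreover $P$ is defined over $F(x)$. Using (\ref{degx}), we obtain
\[\h(P)\le\rho M^{-2\eta_i},\qquad t(P)\ll M^{\eta_i/4},\qquad D(P)\ll M,\qquad m(P)\le m(x).\]
We apply Theorem \ref{height} to $A^\rho$, whose torsion field is $F$. As $\e\le\eta_i/2$, it gives
\[M^{-2\eta_i}\gg M^{-\eta_i/2}\,m(x)^{-b}\,M^{-\eta_i/2}.\]
Therefore
\begin{equation}\label{mx}
m(x)\gg M^{\eta_\rho/b}.
\end{equation}
Inequalities (\ref{degx}) and (\ref{mx}) remain true over the original field $K$.

It remains to pass from a subquotient to a composition factor. For large $M$ the group $\Alt_{m(x)}$ is simple and non-abelian, so it is a subquotient of some composition factor $T=G'/G''$ of $G(x)$. By (\ref{mx}), $\log|T|$ is at least a fixed positive power of $M$. The group $G'$ acts faithfully on the $D(x)$ conjugates of $x$. Fixing these one after another gives a chain of subgroups from $G'$ to $\{1\}$, with successive indices at most $D(x)$. So $T$ has a proper subgroup of index at most $D(x)\ll M$. If $T$ were of Lie type, Theorem \ref{groups} would give $\log|T|\ll(\log M)^2$. For large $M$ the group $T$ is therefore alternating, of degree at least $m(x)$. This proves Theorem \ref{main}.\fin

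\noindent\textbf{Proof of Corollary \ref{solv}.} If $m(x)$ is bounded, then so is $\deg_{\LL}H_x$. There are only finitely many abelian subvarieties of bounded degree, and this gives the first statement.

For the second, we may fix $H=H_x$. Suppose first that $\codim H=d$. An abelian subvariety of codimension at least $d$ that contains $x$ contains $H$, so it equals $H$. Then $x$ is one of the finitely many isolated points of $X\cap H$.

Suppose now that $\codim H>d$. Let $Z_0$ be a component of the Zariski closure of $X^{\oa}\cap(H+A_{\tors})$. Torsion points are dense in the image of $Z_0$ in $A/H$. By Raynaud's theorem \cite{raynaud}, this image is a translate of $B'/H$ for an abelian subvariety $B'\supset H$. Thus $Z_0$ lies in a translate of $B'$, and $\dim Z_0\ge\codim H-\codim B'>d-\codim B'$. As $Z_0$ meets $X^{\oa}$, it is a point. So $X^{\oa}\cap(H+A_{\tors})$ is finite.\fin

\section{Proof of Theorem \ref{simple}}

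\subsection{Removing the division part}

\noindent An isogeny defined over $K$ changes heights by a bounded factor and increases neither the degree nor $m(P)$. We may therefore assume that $\End(A)$ is the ring of integers $\mathcal{O}$ of a C.M.\ field $E$ of degree $2g$. We shall use the following isogeny estimate.

\begin{quoted}\label{isog}\textnormal{\textbf{(Masser--W\"ustholz \cite{MW}; see also \cite{GR1})}} There is $\lambda=\lambda(g)$ with the following property. If $K_1/K$ is finite and $A'/K_1$ is isogenous to $A$ over $K_1$, then there is an isogeny $A'\to A$ of degree $\ll[K_1:K]^{\lambda}$.
\end{quoted}

\noindent Let $P$ have infinite order and class $v$, and put $T=T(P)$. Let $K_1$ be the fixed field of the stabiliser of $v$ in $\Gal(\Kb/K)$. Put $D_1=[K_1:K]$ and $n=|\Gamma v|\le D_1$. The points of $P+T$ are conjugate over $K_1$, so
\begin{equation}\label{DD1}
[K(P):K]\ge D_1|T|.
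\end{equation}

\begin{lemma}\label{beta} There are a non-zero $\beta\in\mathcal{O}$ and an integer $j\ll D_1^{2g\lambda}$ such that $R=\beta P$ satisfies
\[t(R)\le j,\qquad \h(R)\ll(|T|/j)^{1/g}\,\h(P).\]
\end{lemma}
\demo The group $\Gamma_v$ is normal in $\Gal(\Kb/K_1)$. Let $\sigma\in\Gal(\Kb/K_1)$ and $\tau\in\Gamma_v$. The point $\sigma P-P$ is torsion, hence fixed by $\sigma\tau\sigma^{-1}$, and so $\sigma(\tau P-P)=\sigma\tau\sigma^{-1}P-P$. Thus $T$ and $A/T$ are defined over $K_1$.

We compose $A\to A/T$ with the isogeny given by Theorem \ref{isog}. We obtain $\alpha\in\mathcal{O}$ whose kernel contains $T$ with index $N\ll D_1^\lambda$. Then $T_0=N\ker\alpha$ is an $\mathcal{O}$-module contained in $T$, and $j=[T:T_0]\le N^{2g}$.

As an $\mathcal{O}$-module, $A_{\tors}$ is isomorphic to $E/\mathcal{O}$. So $T_0=A[\mathfrak{a}]$ for an ideal $\mathfrak{a}$ of norm $|T_0|$. By Minkowski's theorem, $\mathfrak{a}$ contains an element $\beta\ne0$ with $\|\beta\|\ll|T_0|^{1/(2g)}$. This gives the bound for $\h(R)$. Finally $\beta$ is invertible on $A(\Kb)\otimes\Q$, so $\beta v$ and $v$ have the same stabiliser. Hence $T(R)=\beta T$, which is a quotient of $T/T_0$.\fin

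\subsection{End of the proof}

\noindent Put $m=m(P)$. By (\ref{DD1}) and Lemma \ref{beta}, it suffices to show that
\begin{equation}\label{goal}
\h(R)\gg(jD_1)^{-1/g}(\log2m)^{-\kappa(g)}.
\end{equation}
Fix $r=2gs$, with $s$ an integer so large that $C_1(\log r)/s\le1/4$. Let $b=b(r)$ be as in Proposition \ref{orbit}.

We have $D(R)\le nj\ll D_1^{1+2g\lambda}$. Since $A$ is simple, Theorem \ref{carr} applies to $R$ and gives
\[\h(R)\gg(nj)^{-1/g}(\log2D_1)^{-\kappa(g)}.\]
This implies (\ref{goal}) if $n\le b$, and also if $D_1\le m^{4b}$.

Suppose therefore that $n>b$ and $m^b<D_1^{1/4}$. Proposition \ref{orbit} gives $r$ conjugates of $v$ that are independent over $\Q$. Among them, $s$ are independent over $E$, say $\sigma_1v,\dots,\sigma_sv$. The point $(\sigma_1R,\dots,\sigma_sR)$ then lies in no proper algebraic subgroup of $A^s$. Its height is $s\h(R)$. Its degree $\Delta$ over $F$ satisfies
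\[\Delta\le b\,m^b\,n^{C_1\log r}j^s\le b\,\bigl(jD_1^{1/2}\bigr)^s.\]
Theorem \ref{carr}, applied to $A^s$, yields
\[\h(R)\gg j^{-1/g}D_1^{-1/(2g)}(\log2D_1)^{-\kappa(gs)}\gg(jD_1)^{-1/g}.\]
This proves (\ref{goal}), and with it Theorem \ref{simple}.\fin

\appendix
\section{Appendix: solvable points without complex multiplication}

\noindent For a general abelian variety, the classical result towards Conjecture \ref{lehmer} is Masser's bound, which has exponent $2g+1$ up to logarithms. For elliptic curves with a supersingular prime, Mello \cite{mello} has recently reached the exponent $1+\e$. Masser's bound comes from the following counting theorem.

\begin{quoted}\label{count}\textnormal{\textbf{(Masser \cite{masser}; see also \cite{GR2})}} Let $A/K$ be any abelian variety. There is $c_2\ge1$ such that, for every extension $K'/K$ of degree at most $\Delta$, at most $c_2(\Delta\log2\Delta)^g$ points of $A(K')$ have height at most $1/(c_2\Delta)$.
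\end{quoted}

\noindent Together with the blocks of Section 3, it removes the dependence of the exponent on $g$ for solvable points.

\begin{theo} Let $A/K$ be any abelian variety. Every solvable point $P\in A(\Kb)$ of infinite order satisfies $\h(P)\gg[K(P):K]^{-13/4}$.
\end{theo}
\demo Let $v$ be the class of $P$ and $\Omega$ its orbit under $\Gal(\Kb/K)$. Write $[K(P):K]=t\,|\Omega|$. Let $Q$ be the sum of the $t$ conjugates of $P$ that have class $v$. Then $Q$ is fixed by the stabiliser of $v$, and $\h(Q)=t^2\h(P)$. It suffices to prove that $\h(Q)\gg|\Omega|^{-13/4}$.

Fix a large integer $r$. If $\Omega$ has rank less than $r$, then $Q$ has bounded degree, and Northcott's theorem gives $\h(Q)\gg1$. Otherwise we apply (\ref{blocks}) with $\mathcal{Y}$ the set of all the blocks. By the theorem of P\'alfy \cite{palfy} and Wolf \cite{wolf}, a primitive solvable group of degree $n$ has order at most $n^{3.244}$. We thus obtain $r$ independent conjugates $Q_1,\dots,Q_r$ of $Q$ in an extension of $K$ of degree $\Delta\ll|\Omega|^{3.244}$.

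Let $N$ be the least positive integer with $N^r\ge c_2(\Delta\log2\Delta)^g$. The $(N+1)^r$ points $\sum_jn_jQ_j$ with $0\le n_j\le N$ are distinct and have height at most $r^2N^2\h(Q)$. By Theorem \ref{count} we get $r^2N^2\h(Q)>1/(c_2\Delta)$. Hence $\h(Q)\gg\Delta^{-1-2(g+1)/r}$, which gives the result when $r$ is large enough.\fin

\end{document}
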